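# Leafwise Homotopy Invariance of Higher Signatures and the Novikov Conjecture for Foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Novikov conjecture for foliations, posed by Baum and Connes, for every foliation of a closed manifold whose monodromy groupoid is Hausdorff. More generally, the higher signatures coming from any Hausdorff étale groupoid are invariant under leafwise homotopy equivalence. We assume nothing about the curvature, growth or fundamental groups of the leaves, and we need no invariant transverse measure or metric. The proof does not use the Strong Novikov conjecture. It rests on a quantitative theorem for covering spaces that are defined only up to a finite radius.

## Introduction

The usual approach to a conjecture of Novikov type begins with the homotopy invariance of an index. For proper actions and for foliations this step is known.

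**Theorem 0.1** ([Fu]). *Let a second countable locally compact group $G$ act properly, isometrically and co-compactly on two oriented even-dimensional complete Riemannian manifolds. If they are orientation preserving $G$-homotopy equivalent, their signature operators have the same index in $K_0(C^*(G))$.*

**Theorem 0.2** ([KM], [HS]). *The index of the leafwise signature operator in the $K$-theory of the foliation $C^*$-algebra is an oriented leafwise homotopy invariant.*

To pass from the index to higher signatures one needs injectivity of an analytic assembly map. Recent preprints show that such injectivity fails for reduced group $C^*$-algebras [O1] and for maximal Roe algebras [O2]. We therefore work with the homotopy equivalence itself.

Let $(V,\mathcal F)$ be a smooth closed oriented foliated manifold, and put $\mathcal L_*(V)=\mathcal L(TV)\cap[V]$. Let $\mathcal G$ be a second countable étale Lie groupoid. A *$\mathcal G$-structure* on $\mathcal F$ consists of an open cover $\{U_a\}$, submersions $\pi_a\colon U_a\to\mathcal G^{(0)}$ defining $\mathcal F$, and a cocycle $\gamma_{ab}\colon U_a\cap U_b\to\mathcal G$ with source $\pi_b$ and range $\pi_a$. It has a classifying map $\nu\colon V\to B\mathcal G$. The main examples are the monodromy and holonomy groupoids, restricted to a complete transversal.

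A *leafwise homotopy equivalence* is a smooth map taking leaves to leaves that has a homotopy inverse of the same kind, with smooth homotopies whose tracks lie in leaves. Baum and Connes [BC] conjectured that $\nu_*\mathcal L_*(V)$ is invariant under such maps when $\mathcal G$ is the monodromy groupoid.

They proved this for negatively curved leaves. Connes treated Gelfand–Fuchs classes [Co], and Tu treated amenable and hyperbolic foliations with Hausdorff groupoid [Tu]. Benameur and Heitsch obtained results for Riemannian foliations [BH]. Our main theorem keeps only the Hausdorff condition.

**Theorem A.** *Let $(V,\mathcal F)$ have a $\mathcal G$-structure, where $\mathcal G$ is Hausdorff. For every orientation preserving leafwise homotopy equivalence $f\colon(V',\mathcal F')\to(V,\mathcal F)$ of closed foliated manifolds,*
$$\nu_*f_*\mathcal L_*(V')=\nu_*\mathcal L_*(V)\quad\in H_*(B\mathcal G;\mathbb Q).$$

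The monodromy groupoid is Hausdorff when there are *no vanishing cycles*, that is, when no essential loop in a leaf is a limit of loops that are null-homotopic in their leaves. The holonomy groupoid is Hausdorff for every real analytic foliation.

**Corollary B.** *Suppose that $\mathcal F$ has aspherical leaves and no vanishing cycles. Then every orientation preserving leafwise homotopy equivalence $V'\to V$ preserves the rational Pontryagin classes.*

For a single leaf, Theorem A is the classical Novikov conjecture. In general $B\mathcal G$ is not aspherical, and its cohomology does not come from a group. We deal with this by stretching the transverse directions. The groupoid then defines a covering space of $V$, but only up to a radius logarithmic in the volume. The next theorem applies in that situation. Its terms are defined in Section 1, and $|K|$ denotes the number of vertices.

**Theorem C.** *Let $n\equiv3\pmod4$ and $C_0,C_1>0$. There are $d$ and $R_0$ with the following property. Let $f\colon K'\to K$ be a $C_0$-controlled equivalence of closed $n$-manifolds, and let $K$ have an $R$-local cover with $R\ge R_0$. Then the image of $\mathcal L_*(K)-f_*\mathcal L_*(K')$ in the local Rips complex $\mathcal P_d$ is represented by a real cycle of $\ell^1$-norm at most $|K|e^{-C_1R}$.*

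Our argument does not cover non-Hausdorff groupoids or non-discrete isotropy groups.

Several tools are borrowed. The obstruction category follows [BLR], and the transfer of signature one is that of Bartels and Lück [BL]. Ranicki's instant surgery obstruction [R1] makes its control independent of dimension. The weights in Section 2 are modelled on [BCG], the random selection on exponential clocks [MPX], and the rounding on Maurey's empirical method. Cutting orbits at markers is familiar from dynamics; compare [GWY]. As we recall it, a related principle about chains on paths of linear length occurs in the work on the Bass conjecture [O3]. No result of that work is used.

## 1. Preliminaries on local covers

**Definition 1.1.** A *$C_0$-controlled equivalence* is a simplicial map $f\colon K'\to K$ of connected oriented combinatorial $n$-manifolds without boundary, possibly non-compact, such that:

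- every closed vertex star and every vertex fibre has at most $C_0$ vertices;
- $f_*[K']=[K]$;
- $f$ has a homotopy inverse which, together with the two homotopies, is $C_0$-Lipschitz for the standard path metrics.

A *marking* is a numbering of each vertex fibre, together with a colouring of the vertices of $K$ by at most $C_0^2$ ordered colours such that vertices within distance two have different colours. A *model* is a connected covering of a marked $C_0$-controlled equivalence.

A marking orders the simplices of $K$, and orders those of $K'$ lexicographically, so that $f$ preserves order. An isomorphism between balls of models is understood to preserve the centre, the preimage in $K'$, the orientations and the marking. It is unique if it exists. For each radius there are finitely many isomorphism types of balls.

**Definition 1.2.** An *$R$-local cover* of $K$ is an equivalence relation on edge paths of length at most $10R$ such that:

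- equivalent paths have the same endpoints;
- paths in one simplex with the same endpoints are equivalent;
- $\omega\sim\omega'$ if and only if $\alpha\omega\beta\sim\alpha\omega'\beta$, whenever these paths are defined and have length at most $10R$.

The classes of paths of length at most $R$ starting at $x$ are the vertices of a complex $\widetilde K_x\to K$, constructed as for the universal cover. The projection is an isomorphism on the star of each vertex at distance less than $R$ from the centre. A vertex over $x'$ at distance $k$ from the centre has an $(R-k)$-ball canonically identified with the central ball of $\widetilde K_{x'}$. We pull $K'$ and the marking back to $\widetilde K_x$.

For $1\le d\le R/4$, the *local Rips complex* $\mathcal P_d$ is the following semi-simplicial set. A $k$-simplex is a tuple $(y_0,\dots,y_k)$ of diameter at most $d$ in some $\widetilde K_x$, with $y_0$ the centre. The face omitting $y_0$ is recentred at $y_1$. This complex contains the ordered simplices of $K$.

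**Lemma 1.3.**

1. *There is $C_2$ such that, in every model, a cycle of the mapping cone of $f_*$ lying over a finite subcomplex bounds over the $C_2$-neighbourhood of that subcomplex.*
2. *A sequence of complexes $\widetilde K_x$ arising from marked $C_0$-controlled equivalences, with $R\to\infty$, has a subsequence converging on balls to a model.*

*Proof.* (1) Lift the inverse $g$ so that the homotopy $fg\simeq\mathrm{id}$ lifts. The other homotopy lifts to one from $gf$ to a deck transformation $\theta$. Both $f\theta$ and $f$ are uniformly close to $fgf$. So $g$ and $\theta^{-1}g$ are right and left homotopy inverses, uniformly bounded over $K$.

(2) Pass to a subsequence along which both $\widetilde K_x$ and the pointed triples $(K',K,f)$ converge. By Arzelà–Ascoli the second limit is $C_0$-controlled. The first maps to it isomorphically on all stars, so it is a covering. ∎

**Definition 1.4.** Let $X$ be the vertex set of a disjoint union of models. Suppose it carries a sequence of *decorations*, that is, maps to finite sets. Data attached to vertices, or to tuples of bounded diameter, are *local* if for some $\rho$ they are determined by the isomorphism type of the $\rho$-ball with its first $\rho$ decorations.

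A choice made once for each type is local. We write $\operatorname{Prob}(X)$ for the finitely supported probability measures with the $\ell^1$-metric. The Rips complex $P_d(X)$ consists of those whose support has diameter at most $d$. Finally, $\langle a\rangle=\min(1,\max(0,a))$.

## 2. Concentration arguments

In this section $X$ is any graph whose balls of radius one have at most $D\ge2$ vertices, so that $|B(x,k)|\le D^k$. All constructions take place in one component, with constants independent of $X$.

A *path* is a measurable map $\gamma\colon\mathbb R\to\operatorname{Prob}(X)$ such that
$$d(x,x')\le|t-t'|+2\qquad\text{for }x\in\operatorname{supp}\gamma(t),\ x'\in\operatorname{supp}\gamma(t').$$
Put $\Phi_t\gamma=\gamma(t+\cdot)$ and
$$\operatorname{dist}_T(\gamma,\gamma')=\sup_{-T\le s\le t\le T}\Big\|\int_s^t(\gamma-\gamma')\Big\|_1 .$$
A function of paths with values in $\mathbb R$ or $\ell^1(X)$ is *regular* if it is uniformly continuous for some $\operatorname{dist}_T$ and is computed by a fixed rule in a decorated ball of fixed radius about $\gamma(0)$. Values in $\ell^1(X)$ must be supported in that ball. The *speed* of a function is its Lipschitz constant along $\Phi$.

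### 2.1. Good potentials

**Proposition 2.1.** *Let $0<\varepsilon\le1$ and $A\ge200\log D$. There are integers $r,N$, a finite probability space $\Sigma$, and events $\mathcal B_x\subset\Sigma^{B(x,17r)}$ with the following properties.*

1. *Each $\mathcal B_x$ is determined by a ball of fixed radius about $x$ and has probability at most $e^{-Ar}$.*
2. *If the decoration $E\in\Sigma^X$ avoids every $\mathcal B_x$, there is a regular function $v\ge0$ with values in $\ell^1(X)$, of speed at most $\varepsilon$, with $\|v\|_1=10N$ and $\max_yv_y\ge5$.*

We call such an $E$ a *good potential* for $\varepsilon$.

*Proof.* **Weights.** For a large integer $r$ define
$$\phi_\gamma(y,t)=\frac1r\int_t^{t+r}\sum_x\gamma(s)(x)\,d(x,y)\,ds,\qquad
p_\gamma(y,t)=\frac{D^{-2\phi_\gamma(y,t)}}{\sum_{y'}\langle22r-\phi_\gamma(y',t)\rangle D^{-2\phi_\gamma(y',t)}},$$
$$q_\gamma(y,t)=\int\Big(1-\frac{|s-t|}r\Big)_+p_\gamma(y,s)\,ds,\qquad Q_\gamma(y)=\int_{-r}^{2r}p_\gamma(y,s)\,ds.$$
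Suppose $\gamma$ is supported in $B(x,4r)$ during $[-r,3r)$. For $t\in[-r,2r]$ we have $|\phi_\gamma(y,t)-d(x,y)|\le4r$, and hence
$$p_\gamma(y,t)\le D^{16r-2d(x,y)}.\tag{2.1}$$
Thus $p_\gamma$ has mass at most $D^{-r}$ outside $B(x,17r)$. The cut-off equals one on this ball, so the mass inside lies in $[1-D^{-r},1]$. For $t,t'\in[0,r]$,
$$q_\gamma(y,t)\le Q_\gamma(y),\qquad |q_\gamma(y,t)-q_\gamma(y,t')|\le\frac{|t-t'|}rQ_\gamma(y).\tag{2.2}$$

**Rounding.** A *discrete path at $x$* is a sequence $(\xi_l)_{-r\le l<3r}$ with $\xi_0=x$ and $d(\xi_l,\xi_{l'})\le|l-l'|+3$. There are at most $D^{16r}$ of them. We regard them as step functions and apply the same formulas.

A *rounding* of $\gamma$ is obtained by choosing the $\xi_l$ independently with laws $\int_l^{l+1}\gamma$. Put $\Delta=\phi_\xi-\phi_\gamma$. Then $|\Delta|\le3$. Apart from two end terms, $r\Delta$ is a sum of at most $r$ independent centred variables bounded by $3$. So $\mathbb E|\Delta|=O(r^{-1/2})$. Moreover,
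$$\frac{p_\xi(y,t)}{p_\gamma(y,t)}=\frac{D^{-2\Delta(y,t)}}{\sum_{y'}p_\gamma(y',t)D^{-2\Delta(y',t)}+O(D^{-r})}.$$
Hence there is an integer $C$, depending only on $D$, with
$$p_\xi\le Cp_\gamma,\qquad \mathbb E|p_\xi-p_\gamma|\le Cr^{-1/2}p_\gamma.\tag{2.3}$$

**The bad events.** We choose integers $T_0$, $k$ and $r$, in this order. Put $T_1=CT_0$, $N=\lceil\varepsilon r/40\rceil$ and $e_0=D^{-17r}$. Let $E_y$ be a standard exponential variable, rounded up to a multiple of $e_0$ and replaced by $\infty$ if it exceeds $T_0r$. Its law defines $\Sigma$.

The event $\mathcal B_x$ occurs if some discrete path $\xi$ at $x$ satisfies one of the following.

- (a) $E_y>T_0q_\xi(y,0)$ for all $y\in B(x,17r)$.
- (b) For some $\tau_0,\dots,\tau_{k-1}\in\frac1k\mathbb Z\cap[0,T_1]$, at least $N$ points $y\in B(x,17r)$ satisfy
$$\big|E_y-\max_l\tau_l\,q_\xi(y,lr/k)\big|\le8T_1Q_\xi(y)/k.\tag{2.4}$$

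For fixed $\xi$, (a) has probability at most $e^{1-T_0r/2}$. For fixed $\xi$ and $(\tau_l)$, the events (2.4) are independent, and their probabilities sum to at most $48T_1r/k+1\le50T_1r/k$. Therefore
$$\mathbb P(\mathcal B_x)\le D^{16r}\Big(e^{1-T_0r/2}+(kT_1+1)^k\Big(\frac{2000\,eT_1}{k\varepsilon}\Big)^{N}\Big).$$
This is at most $e^{-Ar}$ when $T_0$, then $k$, then $r$ are large.

**Construction of $v$.** Let $E$ be good, and put $\tau(t)=\min_yE_y/q_\gamma(y,t)$. Since (a) fails for a rounding of $\Phi_t\gamma$, (2.3) gives $\tau(t)\le T_1$. Let $u(t)\in\operatorname{Prob}(X)$ be the normalization of
$$y\longmapsto\Big(\big(1+\tfrac1k\big)\frac{\tau(t)q_\gamma(y,t)}{E_y}-1\Big)_+ .$$
The mass before normalization is at least $1/k$. Let $W$ be the union of the supports of $u(t)$ for $0\le t\le r$. A point of $W$ satisfies $e_0\le E_y<2T_1q_\gamma(y,t)$ for some $t$. By (2.1), $W\subset B(\xi_0,17r)$ for every rounding $\xi$, once $r$ is large.

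We claim that $|W|<2N$. For $y\in W$ put $\Theta_y=\sup_{0\le t\le r}\tau(t)q_\gamma(y,t)$. Then
$$\Theta_y\le E_y<(1+1/k)\Theta_y .$$
Choose $\tau_l\in\frac1k\mathbb Z\cap[0,T_1]$ within $1/k$ of the supremum of $\tau$ on $[lr/k,(l+1)r/k]$. By (2.2),
$$\big|E_y-\max_l\tau_l\,q_\gamma(y,lr/k)\big|\le(2T_1+1)Q_\gamma(y)/k.$$
By (2.3) and Markov's inequality, for large $r$ some rounding satisfies
$$\int_{-r}^{2r}|p_\xi-p_\gamma|(y,s)\,ds\le Q_\gamma(y)/k$$
for at least half of the points $y\in W$. These points satisfy (2.4). Since (b) fails, the claim follows.

Put $v(\gamma)=\frac{10N}r\int_0^ru(t)\,dt$. It has mass $10N$ on fewer than $2N$ points, and speed at most $20N/r\le\varepsilon$. A small change of $\gamma$ in $\operatorname{dist}_{3r}$ changes $\phi_\gamma$ by a small amount uniformly in $y$, and so changes $q_\gamma$ by a factor close to one. Thus $v$ is regular. ∎

### 2.2. Decay of correlations

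We use the Lovász local lemma [EL] in the following form. Suppose finitely many events have probability at most $p$, each is independent of all but at most $m\ge1$ of the others, and $4pm\le1$. Then they can all be avoided, and each has probability at most $2p$ conditional on avoiding any set of the others. By compactness, good potentials exist on every $X$.

For a finite set $\Lambda\subset X$, let $\mu_\Lambda$ be the product measure conditioned on avoiding $\mathcal B_x$ for all $x\in\Lambda$.

**Lemma 2.2.** *Let $U\subset X$ be finite. The laws of $E|_U$ under $\mu_\Lambda$ and $\mu_{\Lambda\cup\{x_0\}}$ differ in total variation by at most $C'e^{-A\,d(x_0,U)/136}$. The constant $C'$ depends only on $|U|$ and the parameters of Proposition 2.1.*

*Proof.* Put $s=17r$ and $p=e^{-Ar}$. It suffices to bound the $\mu_\Lambda$-covariance of $G=1_{\mathcal B_{x_0}}$ with a function $0\le F\le1$ of $E|_U$. Take two independent copies of $E$, marking the second by a prime. Let $\widehat{\mathcal B}_x$ be the event that $\mathcal B_x$ occurs in at least one copy. Twice the covariance equals
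$$Z^{-1}\,\mathbb E\Big[(F-F')(G-G')\prod_{x\in\Lambda}(1-1_{\widehat{\mathcal B}_x})\Big],$$
where $Z$ is the expectation of the product.

Expand the product as follows, starting from $I=\emptyset$. While some unexpanded factor has $2s<d(x,U\cup I)\le4s$, split it into the terms $1$ and $-1_{\widehat{\mathcal B}_x}$. In the second term add $x$ to $I$.

In each final term, the factors with $d(x,U\cup I)\le2s$ use only variables within $3s$ of $U\cup I$. The remaining factors use none of these variables. If $d(x_0,U\cup I)>4s$, exchanging the two copies of these variables changes the sign of the term, so its expectation is zero. Hence only terms with $k=|I|\ge d(x_0,U)/4s-1$ contribute.

At most $(k+|U|)D^{4s}$ factors lie within $4s$ of $U\cup I$. So the number of terms with $|I|=k$ is at most
$$\binom{(k+|U|)D^{4s}}k\le e^{|U|}(eD^{4s})^k.$$
The events indexed by $I$ are independent of each other and of the far factors. By the local lemma, the product of the far factors has expectation at most
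$$Z(1-4p)^{-(k+|U|)D^{4s}}\le2^{k+|U|}Z.$$
The terms with $|I|=k$ therefore contribute at most $(2e)^{|U|}(4eD^{4s}p)^k$. Since $4eD^{4s}p\le e^{-Ar/2}$, summation over $k$ gives the result. ∎

### 2.3. Markers

**Proposition 2.3.** *Let $j,H\ge1$, and let $X$ carry a good potential for $\varepsilon=1/(16j)$. There are regular functions $\lambda_0,\lambda_1,\lambda_2$ with values in $[0,1]$, of speed at most $1/j$, with $\max_a\lambda_a\ge1/2$. There are also regular maps $\beta_a\colon\{\lambda_a>0\}\to\operatorname{Prob}(X)$ such that, along flow segments in their domains:*

1. *$\beta_0$ has speed at most $N_j/H$ and support of size at most $N_j$, where $N_j$ is independent of $H$;*
2. *$\beta_1$ and $\beta_2$ are constant.*

*Proof.* Put $\kappa=4\varepsilon$ and write $v(t)=v(\Phi_t\gamma)$. Suppose $g\colon\mathbb R\to[0,1]$ is $1$-Lipschitz, $g(t)=1$, and $g$ has zeros on both sides of $t$. Let $m_{g,t}$ be the probability measure whose density at $s$ is proportional to the minimum of $g$ between $t$ and $s$. The normalizing integral is at least one. The measure does not change when $t$ moves in an interval on which $g=1$.

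Define
$$a_y(t)=\min\Big\{\langle v_y(t)-4\rangle,\ \big\langle2-\min_{[t-H,t]}v_y\big\rangle,\ \big\langle2-\min_{[t,t+H]}v_y\big\rangle\Big\}.$$
Where $a_y(t)>0$, let the *marker* $\tau_y(t)\in[t-H,t+H]$ be the mean of $m_{\langle v_y-2\rangle,t}$. It depends only on the component of $\{v_y\ge3\}$ containing $t$. Put
$$\chi(s)=\sup_{y,t}\big(a_y(t)-\kappa|s-\tau_y(t)|\big)_+ ,$$
where terms with $a_y(t)=0$ are zero. This function is $\kappa$-Lipschitz.

We claim that $\chi$ has a zero in each interval $J$ of length $\ell=4H+2/\kappa$. The components that contribute on $J$ lie in an interval of length $2\ell$. On that interval the variations of all the $v_y$ sum to at most $2\varepsilon\ell$. Each contributing component uses variation at least $2$. So there are at most $\varepsilon\ell$ markers, and $\{\chi>0\}\cap J$ has measure at most $2\varepsilon\ell/\kappa=\ell/2$.

Put $\bar v=\frac1{4H}\int_{-2H}^{2H}v(t)\,dt$ and
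$$\lambda_0=\langle8\max_y\bar v_y-1\rangle,\qquad\lambda_1=\langle4\chi(0)-1\rangle,\qquad\lambda_2=\min\{\langle3-4\chi(0)\rangle,\,1-\lambda_0\}.$$
These have the stated speed. Either $\lambda_1=1$ or $\lambda_0+\lambda_2=1$.

Let $\beta_0$ be the normalization of $(\bar v-1/16)_+$. It satisfies (1) with $N_j=160N$. Let $\beta_1$ be the average of $v/10N$ against $m_{\langle4\chi\rangle,0}$. This measure is supported in $[-\ell,\ell]$.

Suppose $\lambda_2>0$, so that $\max_y\bar v_y<1/4$. Choose $y$ with $v_y(H)\ge5$. Then $v_y\le1$ somewhere in each of $[0,H]$ and $[H,2H]$, so $a_y(H)=1$. Thus $\chi=1$ somewhere in $[0,2H]$, and likewise somewhere in $[-2H,0]$. Let $\beta_2$ be the average of $v/10N$ against $m_{\langle4-4\chi\rangle,0}$.

Property (2) follows from the invariance of $m_{g,t}$. All formulas use bounded time intervals and denominators bounded below, so they are regular. ∎

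## 3. Controlled $L$-theory

### 3.1. The obstruction category

Let $\mathbb K$ denote non-connective $K$-theory and $\mathbb L=\mathbb L^{\langle-\infty\rangle}$, for additive categories with involution. All our categories are $\mathbb Q$-linear, so symmetric and quadratic $L$-theory agree. We use two standard facts.

- **(F1)** Both functors are invariant under equivalence and idempotent completion, commute with filtered colimits, and vanish in the presence of an Eilenberg swindle. They turn Karoubi filtrations into fibre sequences. See [CP] and [BL].
- **(F2)** If both functors vanish on each member of a family of categories, they vanish on its product. See [Ca], [CP] and [Wi].

Let $X$ be as in Definition 1.4.

**Definition 3.1.** An object of $\mathcal O(X)$ is a local family of countable sets $B_x$ of basis vectors. Each $b\in B_x$ has a *position* $e_b\in\operatorname{Prob}(X)$, supported within a uniformly bounded distance of $x_b=x$.

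A morphism is a local rational matrix of bounded propagation in $X$, with finite rows and columns. We require that, for each $x$ and $\eta>0$, only finitely many non-zero entries join some $b\in B_x$ to a $b'$ with $\|e_b-e_{b'}\|_1>\eta$. The involution is transposition.

**Theorem 3.2.** *Let $h$ be an invertible symmetric matrix in $\mathcal O(X)$, with $h$ and $h^{-1}$ of propagation at most $d_0/2$. Join the vertices of $X$ at distance at most $d_0$. Suppose that for every $j$ the decorations include a good potential for this graph and $\varepsilon=1/(16j)$. Then $[h]=0$ in $\pi_0\mathbb L(\mathcal O(X))$.*

For the rest of this section distances refer to that graph.

### 3.2. Labelled categories

We use indices $\iota=(j,H,i)\in\mathbb N^3$. *Eventually* means: for all large $j$, then for all large $H$ depending on $j$, then for all large $i$ depending on both. A family of non-negative numbers is *$k$-null* if it is eventually smaller than any given positive function of the first $k$ indices. Let $\mathcal O^\infty$ be the category $\prod_\iota\mathcal O(X)$ with eventually equal morphisms identified.

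For $a=1,\dots,6$ fix a level $k_a\in\{1,2\}$ and a bound depending only on the first $k_a$ indices. A *labelled object* is an object of $\mathcal O^\infty$ with the following data, local for each $\iota$:

- *heights* $t_b\in\{1,2,\dots\}$, finite-to-one on each $B_x$;
- numbers $\lambda_a(b)\in[0,1]$ with $\max_a\lambda_a(b)\ge1/4$;
- measures $\beta_a(b)\in\operatorname{Prob}(X)$ whose support sizes obey the fixed bounds, and which for each $\iota$ lie within bounded distance of $x_b$.

Morphisms between labelled objects must have bounded height differences for each $\iota$. The *variation* of a label along a morphism is, for each $\iota$, the supremum of its differences over the non-zero entries.

Let $\mathcal Q$ be the category of labelled objects whose morphisms satisfy two conditions. Each $\lambda_a$ has $0$-null variation. For each $c>0$, the variation of $\beta_a$ over entries with $\lambda_a\ge c$ at both ends is $k_a$-null. The first condition makes the second stable under composition.

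**Proposition 3.3.** *The forgetful map $\mathbb L(\mathcal Q)\to\mathbb L(\mathcal O^\infty)$ is null-homotopic.*

*Proof.* **Mayer–Vietoris.** Let $\mathcal C$ be a category of labelled objects, and let $\mu\ge0$ be a function of the labels whose variation along every morphism tends to zero. Let $\mathcal C[\mu]$ consist of the objects on which $\mu$ has a positive lower bound. The summands $\{\mu\ge c\}$ make $\mathcal C[\mu]\subset\mathcal C$ a Karoubi filtration.

For two such functions,
$$\mathcal C[\mu]/\mathcal C[\min(\mu,\mu')]\longrightarrow\mathcal C[\max(\mu,\mu')]/\mathcal C[\mu']$$
is an equivalence. It is full, and splitting off $\{\mu\ge c\}$ shows that it is essentially surjective. It is faithful because a morphism factoring through $\mathcal C[\mu']$ factors through a summand $\{\mu'\ge c\}$ of its source.

Suppose now that $\max(\mu_1,\dots,\mu_m)$ has a positive lower bound. By (F1) and induction,
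$$\mathbb L(\mathcal C)\simeq\operatorname*{hocolim}_{\emptyset\ne S\subset\{1,\dots,m\}}\mathbb L\big(\mathcal C[\min\nolimits_{a\in S}\mu_a]\big),\tag{3.1}$$
and the same holds for $\mathbb K$.

**Reduction.** Apply this to $\mathcal Q$ and the $\lambda_a$. Let $\mathcal C_S$ be the category of labelled objects in which we require only that $\beta_a$ has $k_a$-null variation for $a\in S$. The functors
$$\mathcal Q[\min\nolimits_S\lambda_a]\to\mathcal C_S\to\mathcal O^\infty$$
are natural in $S$. It therefore suffices to prove $\mathbb L(\mathcal C_S)\simeq0$.

Choose $a\in S$ of least level $k$. Then $\mathcal C_S$ is a filtered colimit of products, over the first $k$ indices, of categories $\mathcal C$ indexed by the remaining ones. In each $\mathcal C$, the measures $\beta_a$ have support of size at most a fixed $m$, and their variation tends to zero. By (F2) it suffices to show that $\mathbb K$ and $\mathbb L$ vanish on $\mathcal C$.

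Let $\mu_l$ be the difference between the $l$-th and $(l+1)$-st largest coordinates of $\beta_a$. Then $\sum_{l\le m}l\mu_l=1$, so (3.1) applies again. On each piece some $\mu_l$ is bounded below. Hence the set of the $l$ heaviest points of $\beta_a(b)$ is eventually preserved by every morphism. Let $y_b$ be the uniform measure on this set.

**The swindle.** Replace $b$ by copies $(b,s)$, $s=0,1,\dots$, with the same vertex and labels, height $t_b+s$, and position
$$e_{(b,s)}=\frac{t_be_b+sy_b}{t_b+s}.$$
Replace a morphism by the direct sum of its copies. For a non-zero entry we have $y_b=y_{b'}$, so
$$\|e_{(b,s)}-e_{(b',s)}\|_1\le\frac{t_b\|e_b-e_{b'}\|_1+2|t_b-t_{b'}|}{t_b+s}.$$
Over each vertex this exceeds a given $\eta$ only finitely often. The shift $s\mapsto s+1$ moves positions by at most $2/(t_b+s)$. We have thus defined an endofunctor $F$, compatible with the involution, with a natural unitary isomorphism $F\cong\mathrm{id}\oplus F$. So $\mathbb K$ and $\mathbb L$ vanish on every piece. ∎

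### 3.3. Proof of Theorem 3.2

We lift the constant family $h$ to the idempotent completion of $\mathcal Q$.

**Heights.** Fix a radius that determines the object underlying $h$. The types of its basis vectors form a countable set. Join two types if an entry of $h$ or $h^{-1}$ joins them somewhere in $X$. By locality this graph is locally finite. It therefore has a finite-to-one function to the positive integers that changes by at most one along edges. Use this function as the height.

**Spaces of paths.** Fix $\iota=(j,H,i)$. Choose $T\in\mathbb N$ such that the functions of Proposition 2.3 are uniformly continuous for $\operatorname{dist}_T$. For $m\ge2$ put $L=m(2T+4)$. Let $Z_x$ consist of the sequences $\mu=(\mu_0,\dots,\mu_L)$ in $\operatorname{Prob}(X)$ such that
$$d(x,y)\le1+\frac lm,\qquad d(y,y')\le1+\frac{|l-l'|}m\qquad(y\in\operatorname{supp}\mu_l,\ y'\in\operatorname{supp}\mu_{l'}).$$
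It is a finite union of products of simplices. A point $\mu$ gives the path $\gamma_\mu(t)=\mu_{\lfloor m(t+T+3)\rfloor}$, with the index truncated to $[0,L]$.

Put $\sigma_x\mu=(\delta_x,\mu_0,\dots,\mu_{L-1})$. To homotope the identity to $\sigma_x$, move the $l$-th entry linearly from $\mu_l$ to $\mu_{l-1}$, for $l=L,\dots,0$ in turn, with $\mu_{-1}=\delta_x$. This stays in $Z_x$, because an integer at most $1+1/m$ is at most $1$. Since $\sigma_x^{L+1}$ is constant, $Z_x$ is contractible.

If $d(x,x')\le1$, then $\sigma_x^m$ defines a map $\varphi_{x'x}\colon Z_x\to Z_{x'}$, and $\varphi_{xx}\simeq\mathrm{id}$. If $\{x,x',x''\}$ has diameter at most one, then
$$\varphi_{x''x'}\varphi_{x'x}\simeq\varphi_{x''x}.$$
For this homotopy, first move the initial $m$ entries from $\delta_{x'}$ to $\delta_x$. Then apply $\sigma_x^m$ to the homotopy $\sigma_x^m\simeq\mathrm{id}$.

Let $\mu'$ lie on the track of $\mu$ under one of these homotopies. Beyond index $2m$, it is $\mu$ shifted by $k$ places up to some index and by $k+1$ places after it, with at most one interpolated entry. Here $k\le2m$. The integrals defining $\operatorname{dist}_T$ telescope, so
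$$\operatorname{dist}_T(\gamma_{\mu'},\Phi_s\gamma_\mu)=O(1/m)\qquad\text{for some }|s|\le2.\tag{3.2}$$

The maps and the stages of the homotopies are $1$-Lipschitz for $\max_l\|\cdot\|_1$. Triangulate the $Z_x$ with small mesh, and let $C_x$ be their rational chain complexes. Apply cellular approximation to the maps, and then to the homotopies relative to their ends. This keeps the image of each cell within a fixed multiple of the mesh of its original image. We obtain augmentation preserving chain maps $c_{x'x}$ and homotopies
$$c_{x''x'}c_{x'x}\simeq c_{x''x},\qquad c_{xx}\simeq1.\tag{3.3}$$
All choices are made locally.

Label a simplex by the values of Proposition 2.3 at its barycentre, taking $\beta_a=\delta_x$ where $\lambda_a=0$. Choose $m$ large, and then the mesh small, so that the errors from (3.2) and from the approximation change these values by at most $1/i$.

Along the differentials, the $c_{x'x}$ and the homotopies (3.3), each $\lambda_a$ then varies by at most $2/j+1/i$. Where the corresponding $\lambda_a$ exceeds $2/j$ at both ends, $\beta_0$ varies by at most $2N_j/H+1/i$, and $\beta_1,\beta_2$ vary by at most $1/i$. These three bounds are $0$-null, $1$-null and $2$-null respectively.

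**The transfer.** Put $M=\bigoplus_b\operatorname{End}(C_{x_b})$, with the positions and heights of the $b$. A basis vector of $\operatorname{End}(C_x)$ is a pair of simplices, with labels $(\lambda_a,\beta_a)$ and $(\lambda_a',\beta_a')$. Give it the six labels
$$\Big(\min(\lambda_a,\lambda_a'),\tfrac12(\beta_a+\beta_a')\Big),\qquad\big(|\lambda_a-\lambda_a'|,\beta_a''\big)\qquad(a=0,1,2).$$
Here $\beta_a''$ is the measure of the simplex with the larger $\lambda_a$, or the average in case of equality. The level is $1$ for $a=0$ and $2$ otherwise. These labels are symmetric in the pair, and one of the six weights is at least $1/4$.

For $g=h^{\pm1}$ define
$$\tilde g(b\otimes F)=\sum_{b'}g_{b'b}\,b'\otimes c_{x'x}Fc_{xx'},\qquad x=x_b,\quad x'=x_{b'}.$$
By (3.3), $\widetilde{h^{-1}}$ is a chain homotopy inverse of $\tilde h$. By the bounds above, these maps, the homotopies and the differential are morphisms of $\mathcal Q$ in each degree.

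The pairing $\operatorname{str}(FF')$ on $\operatorname{End}(C_x)$ is a signed permutation matrix that preserves labels. Composing it with $\tilde h$ gives the graded symmetric pairing
$$\Theta(b\otimes F,b'\otimes F')=h_{b'b}\operatorname{str}(c_{x'x}Fc_{xx'}F').$$
Its adjoint $M\to M^{-*}$ is a chain equivalence in $\mathcal Q$.

The lengths of these complexes are unbounded in $\iota$, so we pass to a form. On $M_0\oplus M_{-1}^*$ put
$$S\big((\xi,\eta),(\xi',\eta')\big)=\Theta(\xi,\xi')+\eta(\partial\xi')+\eta'(\partial\xi).$$
Up to signs on the summands, $S$ is one differential of the mapping cone of $M\to M^{-*}$. A contraction of that cone gives $\Gamma$ in $\mathcal Q$ with $S\Gamma S=S$. Then $e=\Gamma S$ is idempotent and $e^*Se=S$. The restriction of $S$ to $\operatorname{im}e$ is non-singular, with inverse $e\Gamma e^*$. It defines a class in $\pi_0\mathbb L(\mathcal Q)$.

**Forgetting the labels.** The homology of $\operatorname{End}(C_x)$ is spanned by the identity. Splitting these complexes locally gives, in $\mathcal O(X)$,
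$$M_0=I\oplus\partial M_1\oplus U,\qquad M_{-1}=\partial U\oplus U'.$$
Here $I$ is spanned by the $b\otimes\mathrm{id}$, and $\partial\colon U\to\partial U$ is an isomorphism.

The form $S$ on $U\oplus(\partial U)^*$ is non-singular, with Lagrangian $(\partial U)^*$. Its orthogonal complement is isometric to the sum of $\Theta$ on $I\oplus\partial M_1$ and the zero form on $U'^*$. Boundaries pair trivially with cycles. Also $\operatorname{str}(c_{x'x}c_{xx'})=1$, since it is a Lefschetz number on a contractible complex. Thus $\Theta|_I=h$.

Hence $S$ is the sum of $h$, a hyperbolic form and a zero form. Our class therefore maps to the constant family $[h]$ in $\pi_0\mathbb L(\mathcal O^\infty)$. By Proposition 3.3 this family vanishes. By (F1) it already vanishes in a product over a non-empty set of indices. Projecting to one factor gives $[h]=0$. ∎

## 4. Local $L$-classes

### 4.1. The character

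For an open subset $U$ of a compact polyhedron, let $\mathcal D(U)$ be the continuously controlled germ category over $\mathbb Q$. Its objects are countable bases with positions in $U$. Its morphisms are matrices with finite rows and columns, having over each compact set only finitely many non-zero entries longer than any given $\eta>0$. Two matrices are identified if they differ in finitely many entries over each compact set. One restricts to an open subset by discarding basis vectors.

The functor $Y\mapsto\mathbb L(\mathcal D(Y\setminus*))$ is a reduced homology theory on compact pointed polyhedra, with coefficients $\Sigma\mathbb L(\mathbb Q)$; see [CP], and [We] for restriction. By [WW] it is naturally equivalent to $Y\wedge\Sigma\mathbb L(\mathbb Q)$. The signature gives maps $\mathbb L(\mathbb Q)\to\Sigma^{4k}H\mathbb Q$.

For a closed oriented PL manifold $K$, the germ of $K\times[0,\infty)$ is its symmetric fundamental class. These maps send it to $\mathcal L_*(K)$ [R2, §16]. This is Thom's description of the $L$-class by signatures of transverse preimages.

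We need an invariant version. Let $P$ be a simplicial complex of bounded degree. Let $\mathcal R$ be a groupoid of simplicial isomorphisms between open stars of simplices, closed under restriction to smaller stars. Let $\mathcal D(P)^{\mathcal R}$ be the category of objects over the stars, equipped with coherent isomorphisms for the restrictions and for $\mathcal R$.

**Lemma 4.1.** *There are homomorphisms*
$$\pi_{n+1}\mathbb L(\mathcal D(P)^{\mathcal R})\longrightarrow H_{n-4k}\big(C^{\mathrm{lf}}_*(P;\mathbb Q)^{\mathcal R}\big).$$
*They are natural under shrinking $\mathcal R$ and under inclusions of invariant subcomplexes. On a finite component, after forgetting invariance, they are the usual character.*

*Proof.* Let $\mathcal J$ be the category of open stars, with the embeddings generated by inclusions and by $\mathcal R$. The coherent isomorphisms and the natural equivalence above give maps
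$$\mathbb L(\mathcal D(P)^{\mathcal R})\to\operatorname*{holim}_{U\in\mathcal J}\mathbb L(\mathcal D(U))\to\operatorname*{holim}_{U\in\mathcal J}U^+\wedge\Sigma^{4k+1}H\mathbb Q.$$
The last diagram is represented by the simplicial chain complexes of the $U^+$.

In degree $p$, its value on the star of $\sigma$ is the product of the orientation lines of the $p$-simplices containing $\sigma$. This is the homotopy right Kan extension of the orientation line from the groupoid of $p$-simplices, since the comma categories are equivalent to sets. That groupoid has finite automorphism groups, so its higher rational cohomology vanishes. The homotopy limit is therefore the ordinary limit, which is the complex of invariant chains. Each step has the stated naturality. ∎

### 4.2. A local filling

Fix $n\equiv3\pmod4$ and $C_0$. Take the disjoint union $K'\to K$ of one model of each isomorphism type, with vertex set $X_0$.

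Triangulate $K\times[0,\infty)$ in the standard way, with the $l$-th barycentric subdivision at height $l$. Do the same for $K'$. Give each simplex the position in $K$ of its barycentre. The symmetrized Alexander–Whitney map makes their chain complexes into symmetric pairs in $\mathcal O(X_0)$. The map $f_*$ preserves the structures on the boundaries.

These pairs are Poincaré, and $f_*$ is a chain equivalence, in $\mathcal O(X_0)$. To see this, construct contractions of the mapping cones by induction on degree. The required primitives exist in neighbourhoods of bounded combinatorial radius, by local Poincaré duality and Lemma 1.3(1). Choosing each primitive with least Euclidean norm makes the contractions local. For the duality maps, the control at infinity holds because the mesh tends to zero.

Glue the two pairs along $f_*$, reversing the orientation of $K'$. The result is an $(n+1)$-dimensional Poincaré complex. Since $4$ divides $n+1$, algebraic surgery [R2] represents its class by an invertible symmetric matrix $h$. Choose $d_0$ as in Theorem 3.2, and let $D$ bound the size of the $d_0$-balls. These numbers depend only on $n$ and $C_0$.

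Now fix $A\ge200\log D$. Let $X$ be the union of all models with all sequences of good potentials for the $d_0$-graph and $\varepsilon=1/(16j)$, $j=1,2,\dots$. Every model occurs, by the local lemma. From here on distances are again measured in $K$.

**Proposition 4.2.** *There is a cycle $z$ on $K$, determined by marked vertex stars and their preimages, which represents $\mathcal L_*(K)-f_*\mathcal L_*(K')$ on each finite model. For some $d$ there is a local chain $w$ on $P_d(X)$ with $\partial w=z$.*

*Proof.* Let $\mathcal R_0$ be generated by the isomorphisms of marked vertex stars with their preimages, ignoring the potentials. The germ of the glued complex is a Poincaré complex in $\mathcal D(K)^{\mathcal R_0}$. Indeed, over a compact subset of an open star, the construction at large height uses only that star. Let $z$ represent the image of this germ under Lemma 4.1. It has the first property.

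For $\rho\ge2d$, let $\mathcal R_\rho$ be the groupoid on $P_d(X)$ generated by the isomorphisms of $\rho$-balls that preserve the first $\rho$ potentials. Taking germs gives a functor
$$\mathcal O(X)\longrightarrow\operatorname*{colim}_{d,\rho}\mathcal D(P_d(X))^{\mathcal R_\rho}.$$
The coherence conditions hold because isomorphisms of balls are unique.

By Theorem 3.2, the glued complex is zero in $L$-theory over $X$. By (F1) its germ is zero at some finite stage. Lemma 4.1 then shows that $z$ bounds an $\mathcal R_\rho$-invariant chain. Such a chain is local. ∎

### 4.3. Proof of Theorem C

Choose $A\ge200\log D$ with
$$\frac A{408\,d_0}\ge C_1+\log C_0+1.$$
Take $z,w,d$ from Proposition 4.2, and let $\rho\ge2d$ be a radius of locality for $w$. By antisymmetrization we regard $z$ and $w$ as ordered chains. Their coefficients take finitely many values.

Mark the given equivalence $K'\to K$. On $\widetilde K_x$ choose the first $\rho$ potentials independently, each conditioned on avoiding its bad events centred within $R/2$ of the centre. Call the resulting law $\mathbb P_x$.

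For large $R$, every possible decorated central $3\rho$-ball occurs in $X$. Otherwise Lemma 1.3(2) would give a limit model with $\rho$ good potentials containing a ball that does not occur in $X$. Completing these potentials to a sequence would give a contradiction. So $w$ is defined near the centre and satisfies $\partial w=z$ there. The cycle $z$ on $\widetilde K_x$ is the lift of the cycle $z$ on $K$, because it depends only on stars.

Define a real chain on $\mathcal P_d$ by
$$\bar w(y_0,\dots,y_k)=\mathbb E_x\,w(y_0,\dots,y_k),$$
where $y_0$ is the centre of $\widetilde K_x$.

Consider the coefficient of $\partial\bar w$ on a simplex centred at $x$. If every term used $\mathbb P_x$, it would equal the coefficient of $z$. The terms in which a vertex is inserted in the first place instead use $\mathbb P_{x'}$, for a centre at distance at most $d$.

The two sets of conditioned events differ in at most $C_0^R$ vertices. For large $R$, these vertices have distance at least $R/3d_0$ in the $d_0$-graph from the central $3\rho$-ball. By Lemma 2.2, the two laws on that ball differ by
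$$O\big(C_0^R\,e^{-AR/408d_0}\big)=O\big(e^{-(C_1+1)R}\big).$$
The implied constant is independent of $K$ and $R$.

In degrees at most $n$, the complex $\mathcal P_d$ has $O(|K|)$ simplices, each with boundedly many cofaces. Thus $\|z-\partial\bar w\|_1\le|K|e^{-C_1R}$ for large $R$. ∎

## 5. Higher signatures of foliations

### 5.1. Proof of Theorem A

We may assume that $V$ is connected. Multiply the manifolds and their leaves by a torus $T^k$, and replace $\mathcal G$ by $\mathcal G\times\mathbb Z^k$. By the Künneth formula we may thus assume $n=\dim V\equiv3\pmod4$.

**Stretching.** Choose metrics $g$ on $TV$ and $g_\perp$ on $TV/T\mathcal F$. For $0<\delta\le1$ put
$$g_\delta=g+\delta^{-2}g_\perp,$$
and do the same on $V'$.

In a foliation chart $(x,y)$ substitute $y=y_0+\delta u$. In the coordinates $(x,u)$, the metric $g_\delta$ is uniformly positive definite and has uniformly bounded derivatives of each order. So these metrics have uniformly bounded geometry. The map $f$, its inverse and the homotopies preserve the leaf directions, so they are uniformly Lipschitz.

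Manifolds of uniformly bounded geometry have uniformly bi-Lipschitz triangulations of any fixed small mesh [At], [BDG]. Choose such triangulations $K$ and $K'$, and a simplicial approximation to $f$. The homotopy inverse shows that its fibres have bounded diameter. We obtain $C_0$-controlled equivalences with $C_0$ independent of $\delta$, and $|K|=O(\delta^{-n})$.

**The local cover.** Take the cover $\{U_a\}$ finite, and fix a shrinking of it with compact closures. With the mesh small enough, the closed star of each vertex $x$ lies in a member of the shrinking, of index $a(x)$. Put $\pi(x)=\pi_{a(x)}(x)$, and fix a metric on $\mathcal G^{(0)}$. Each $\pi_a$ varies by $O(\delta)$ on such a star.

The relevant values of the cocycle lie in a compact subset of $\mathcal G$. So for an edge from $x$ to $x'$, the arrow $\gamma_{a(x')a(x)}(x)$ extends to a bisection over a ball of fixed radius about $\pi(x)$. The associated local diffeomorphisms are $\Lambda$-Lipschitz for a fixed $\Lambda\ge2$. They move $\pi(x)$ to within $O(\delta)$ of $\pi(x')$.

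For a large integer $R$ put $\delta=\Lambda^{-30R}$, and let $N_x$ be the ball of radius $\sqrt\delta$ about $\pi(x)$. Let $\omega$ be an edge path from $x$ to $x'$ of length at most $10R$. The product $\gamma_\omega$ of its bisections is defined on $N_x$, because $\Lambda^{10R}\sqrt\delta\to0$. It moves $\pi(x)$ into $N_{x'}$, because $\Lambda^{10R}\delta=o(\sqrt\delta)$.

Call two paths with the same endpoints equivalent if their bisections agree on $N_x$. Since $\mathcal G$ is Hausdorff and $N_x$ is connected, this holds as soon as they agree at one point. The relation is therefore preserved and reflected by adding edges at either end. Paths in a simplex with the same endpoints are equivalent by the cocycle identity. We have constructed an $R$-local cover.

Apply Theorem C with $C_1=30n\log\Lambda+1$. For a fixed $d$, the image of $\mathcal L_*(V)-f_*\mathcal L_*(V')$ in $\mathcal P_d$ is represented by a cycle $\zeta_R$ with
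$$\|\zeta_R\|_1=O(e^{-R}).\tag{5.1}$$

**Extending the classifying map.** Use the fat realization for $B\mathcal G$. Let $\sigma$ be a $k$-simplex of $\mathcal P_d$ centred at $x$, with $k\le n+1$. The bisections joining its successive vertices determine a sheet of $\mathcal G^{(k)}$ over a neighbourhood of $\pi(x)$. Each face map takes this sheet locally diffeomorphically to the sheet of the corresponding face.

We construct maps $\theta_\sigma\colon\Delta^k\to\mathcal G^{(k)}$, compatible with faces, that lie in these sheets over $O(\delta)$-neighbourhoods of $\pi(x)$. On the ordered simplices of $K$, use the cocycle itself. For any other simplex, the faces prescribe a map from $\partial\Delta^k$ to the sheet, which we extend by coning in normal coordinates.

The maps $u\mapsto[\theta_\sigma(u),u]$ define a map from the $(n+1)$-skeleton of $\mathcal P_d$ to $B\mathcal G$. On $K$ it is the classifying map $\nu$. Since $d$ is fixed, the $\theta_\sigma$ are uniformly Lipschitz and take values in fixed compact sets, independently of $R$.

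Let $c\in H^p(B\mathcal G;\mathbb R)$. By the simplicial de Rham theorem [Du], it is represented by compatible closed forms on the spaces $\mathcal G^{(k)}\times\Delta^k$. Their integrals over our simplices are bounded independently of $R$. By (5.1),
$$\big\langle c,\ \nu_*\mathcal L_*(V)-\nu_*f_*\mathcal L_*(V')\big\rangle=O(e^{-R}).$$
The left side does not depend on $R$, so it is zero. As $c$ was arbitrary, Theorem A follows. ∎

### 5.2. On the proof of Corollary B

Let $\mathcal G$ be the monodromy groupoid on a complete transversal. It is Hausdorff by hypothesis. The universal covers of the leaves are contractible, so $\nu$ is a weak homotopy equivalence [Ha]. Theorem A gives $f_*\mathcal L_*(V')=\mathcal L_*(V)$. By Poincaré duality, $\mathcal L(TV')=f^*\mathcal L(TV)$. The $L$-class determines the rational Pontryagin classes. ∎
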